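# The Morita classes are nonzero and the Eisenstein classes are zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** There are two classical infinite families of candidate classes in the unstable rational homology of automorphism groups of free groups: the Morita classes and the Eisenstein classes. We prove that every Morita class is nonzero and every Eisenstein class is zero. We also prove that the generalized Morita class of the tetrahedron is nonzero, so that it generates $H_8(\mathrm{Out}\,F_7;\mathbb Q)$.

## 1. Introduction

Homology has rational coefficients unless stated otherwise. Morita [Mo1] and Conant–Kassabov–Vogtmann [CKV] constructed classes

$$\mu_k\in H_{4k}(\mathrm{Out}\,F_{2k+2}),\qquad \mathcal E_k\in H_{4k+3}(\mathrm{Aut}\,F_{2k+3})\qquad(k\ge1).$$

Morita conjectured that all the $\mu_k$ are nonzero. Conant, Hatcher, Kassabov and Vogtmann call it "one of the big open questions" to determine which $\mu_k$ and $\mathcal E_k$ are nonzero [CHKV]. There is also a generalized Morita class $\mu(G)$ for each odd-valent graph $G$. Finding nonzero ones is Problem 37 of [Mo2]; see also [BV, Question 31].

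### Previous results

- The classes $\mu_1,\mu_2,\mu_3$ were shown to be nonzero by Morita [Mo1], Conant–Vogtmann [CV1] and Gray [Gr]. The last two proofs use computers.
- Every $\mu_k$ dies after one stabilization [CV2] and is represented by a torus [CHKV].
- The classes $\mathcal E_1$ and $\mathcal E_2$ are listed as nonzero in [CHKV]. In 2026, Grego, Vítek and Willwacher [GVW] showed that both are in fact zero.
- Bartholdi [Ba] computed $H_8(\mathrm{Out}\,F_7)\cong\mathbb Q$. Whether its generator comes from a gluing construction such as $\mu(G)$ was left open in [CHKV].

### Results

**Theorem A.**

1. $\mu_k\neq0$ for every $k\ge1$.
2. For $k\ge2$, the image of $\mu_k$ in $H_{4k}(GL_{2k+2}(\mathbb Z))$ is nonzero.

**Theorem B.** $\mathcal E_k=0$ for every $k\ge1$.

**Theorem C.** The class $\mu(K_4)$ of the complete graph on four vertices is nonzero. It therefore generates $H_8(\mathrm{Out}\,F_7)$.

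Theorems A and B together answer the question of [CHKV] completely. To my knowledge, Theorem B for $k\ge3$ and Theorem C are new, and Theorem A goes beyond the cases $k\le3$ listed above.

There is one caveat about priority. The paper [GVW] cites recent work, its reference [14], that introduces sign-twisted analogues $\nu^{\mathrm{KMP}}_{2k}$ of the Morita classes. I have not been able to consult that work. It may well contain Theorem A, in which case priority for that theorem belongs to its authors.

### Method

Giansiracusa and Tillmann [GT] observed that the classifying map of a bundle that bounds a handlebody bundle factors, by a transfer, through a suspension spectrum. This kills certain stable classes, which therefore become obstructions to bounding.

Something similar holds for the stable classes of $GL_n(\mathbb Z)$. A family of graphs is, up to homotopy, a family of handlebodies. The corresponding factorization through $QS^0$ is due to Igusa [Ig], and we use it in the strong form proved by Galatius [Ga]. It implies that any filling of the Morita torus in $\mathrm{Aut}\,F_n$ has period $0$ against every stable form. We then construct a stable form against which any filling in $GL_n(\mathbb Z)$ has period $\pm1$. So the torus has no filling.

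That two different vanishings of Borel classes should detect $\mu_k$ was proposed by Morita–Sakasai–Suzuki [MSS]. Our use of Eisenstein series of differential forms follows Harder [Ha]. The same period calculation gives Theorem A(2), and a transfer to double covers then gives Theorem C. Theorem B has an independent algebraic proof.

## 2. The Morita tori

Let $G$ be a finite connected graph whose valences are odd and at least $3$. Form $Y_G$ by attaching a loop $a_v$ at each vertex $v$. For a half-edge $h$ of $G$ at $v$, let $\delta_h$ be the homotopy equivalence of $Y_G$ that wraps that end of the edge once around $a_v$.

The $\delta_h$ commute, and their product over all $h$ at a given vertex is homotopic to the identity. This gives a homomorphism

$$A_G=\prod_v \mathbb Z^{\mathrm{val}(v)}/\mathbb Z\longrightarrow \mathrm{Out}(\pi_1Y_G).$$

The class $\mu(G)$ is the image of the fundamental class of $A_G$. By [CHKV], $\mu_k$ is a nonzero multiple of $\mu(\Theta_k)$, where $\Theta_k$ consists of two vertices joined by $2k+1$ edges.

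Put $n=2k+2$. Collapsing one edge of $\Theta_k$ gives $F_n=F(a,b,x_1,\dots,x_{2k})$. The group $A_{\Theta_k}$ lifts to the subgroup $A\cong\mathbb Z^{4k}$ of $\mathrm{Aut}\,F_n$ generated by

$$\rho_i:x_i\mapsto x_ia,\qquad \lambda_i:x_i\mapsto bx_i .$$

Here and below, generators not mentioned are fixed.

For $W=\mathbb R^p\times0\subset\mathbb R^n$, let

$$N_p=1+\mathrm{Hom}(\mathbb R^n/W,W)\subset GL_n(\mathbb R).$$

Abelianization maps $A$ isomorphically onto $N_2(\mathbb Z)$.

## 3. The period calculation

### Notation

Let $X_n$ be the space of positive definite $n\times n$ matrices, with action $g\cdot q=g^{-T}qg^{-1}$ and metric $\mathrm{tr}((q^{-1}dq)^2)$. It is a complete, simply connected manifold of nonpositive curvature. Let $q_1$ be the identity matrix. A form on $X_n$ is *invariant* if it is $GL_n(\mathbb R)$-invariant. Invariant forms on a symmetric space are closed.

Points $y_0,\dots,y_i\in X_n$ span a *barycentric simplex*, which sends $(t_j)$ to the minimizer of $\sum t_j\,\mathrm{dist}(\cdot,y_j)^2$. This simplex is smooth and depends smoothly on its vertices. The construction commutes with faces, isometries and totally geodesic isometric embeddings.

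For a group $\Gamma$, let $C_*(\Gamma)$ be the real bar complex, spanned by tuples $(g_0,\dots,g_i)$ modulo left translation. Given a homomorphism $\Gamma\to GL_n(\mathbb Z)$ and a point $q\in X_n$, barycentric simplices with vertices $g_j\cdot q$ define a chain map

$$\sigma_q:C_*(\Gamma)\to C_*^{\rm smooth}(X_n)_{GL_n(\mathbb Z)}.$$

For an invariant form $\Omega$, write $\langle\Omega,C\rangle_q=\int_{\sigma_q(C)}\Omega$.

**Lemma 1.** Let $\Gamma\subset GL_n(\mathbb Z)$. Suppose $d_t\in GL_n(\mathbb R)$ satisfies $d_t^{-1}gd_t\to1$ as $t\to\infty$, for every $g\in\Gamma$. Then $\langle\Omega,C\rangle_{d_t\cdot q_1}\to0$ for every invariant form $\Omega$ of positive degree and every chain $C$ of $\Gamma$ of that degree.

*Proof.* Translate each of the finitely many simplices by $d_t^{-1}$. Its vertices tend to $q_1$, so it converges in $C^1$ to a constant simplex. ∎

For the rest of this section, let $n\ge4$ be even, let $D=2n-4$, and let $p\in\{2,n-2\}$. Then $\dim N_p=D$. Put

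$$d_t=\mathrm{diag}(tI_p,I_{n-p}),\qquad q_t=d_t\cdot q_1 .$$

Conjugation by $d_t$ is multiplication by $t$ on the vector group $N_p$.

**Proposition 2.** There is an invariant $(D+1)$-form $\Omega$ on $X_n$, independent of $p$, with the following property. Let $z\in C_D(N_p(\mathbb Z))$ represent the fundamental class, and suppose $z=\partial C$ with $C\in C_{D+1}(GL_n(\mathbb Z))$. Then

$$\lim_{t\to\infty}\langle\Omega,C\rangle_{q_t}=\begin{cases}\pm1&\text{if }p=2,\\ 0&\text{if }p>2.\end{cases}$$

The proof has four steps.

### Step 1. Forms attached to planes

Write $V=\mathbb R^n$, and let $\mathrm{Gr}$ be the Grassmannian of $2$-planes in $V$. For $U\in\mathrm{Gr}$, choose bases of $U$ and $V/U$.

The $q$-orthogonal projection $V\to U$ lies in an affine space over $\mathrm{Hom}(V/U,U)$. The chosen bases give that affine space a constant volume form, the wedge of the matrix entries in a fixed order. Pulling it back gives a closed $D$-form $\omega_U$ on $X_n$. Also put

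$$h_U(q)=\mathrm{vol}_q(\text{basis of }U)^{\,n-2}\;\mathrm{vol}_q(\text{basis of }V/U)^{-2}.$$

The map $\phi\mapsto g_1\phi g_2^{-1}$ on $\mathrm{Hom}(V/U,U)$ has determinant $\det(g_1)^{n-2}\det(g_2)^{-2}$. This is positive because $n$ is even. Hence a change of bases multiplies $h_U$ and $\omega_U$ by reciprocal positive constants.

It follows that

$$h_U\omega_U,\qquad \Psi_U=dh_U\wedge\omega_U,\qquad r(q,U)=h_U(q_1)/h_U(q)$$

do not depend on the bases. They are smooth in $(q,U)$, and $g^*\Psi_{gU}=\Psi_U$ for all $g\in GL_n(\mathbb R)$. If $gU=U$, then

$$g^*\omega_U=\kappa\,\omega_U,\qquad g^*h_U=\kappa^{-1}h_U,\qquad \kappa=\det(g|_U)^{n-2}\det(g|_{V/U})^{-2}.\tag{1}$$

Each $q$ induces a metric on $T_U\mathrm{Gr}=\mathrm{Hom}(U,V/U)$, and hence a measure $\nu_q$ on $\mathrm{Gr}$. In matrix coordinates at $U$, its density is $h_U(q)^{-1}$. Therefore

$$\nu_q=r(q,\cdot)\,\nu_{q_1},\qquad g_*\nu_q=\nu_{g\cdot q}.\tag{2}$$

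### Step 2. The Eisenstein series

For a rational plane $U$, use $\mathbb Z$-bases of $U\cap\mathbb Z^n$ and $\mathbb Z^n/(U\cap\mathbb Z^n)$. Then $h_U$ and $\omega_U$ are canonical, and $h_U(q_1)=\mathrm{covol}(U\cap\mathbb Z^n)^n$.

We use the following theorem of Schmidt [Sc]; see also [HK].

> The number of rational planes with $\mathrm{covol}(U\cap\mathbb Z^n)\le T$ is asymptotic to a positive constant times $T^n$. As $T\to\infty$, these planes equidistribute in $\mathrm{Gr}$ for the $O(n)$-invariant measure.

By partial summation, the measures

$$m_s=s\sum_{U\text{ rational}}h_U(q_1)^{-1-s}\,\delta_U\qquad(s>0)$$

are finite and converge weakly to $c\,\nu_{q_1}$ as $s\to0^+$, for some $c>0$. Here $\delta_U$ is the Dirac mass at $U$.

Since $\mathrm{Gr}$ is compact, the series

$$E(s)=\sum_{U\text{ rational}}h_U^{-s}\,\omega_U=\sum_{U\text{ rational}}h_U^{-1-s}\,(h_U\omega_U)$$

converges absolutely and locally uniformly, with all derivatives, for $s>0$. It is $GL_n(\mathbb Z)$-invariant, and

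$$dE(s)|_q=-\int_{\mathrm{Gr}} r(q,U)^{1+s}\,\Psi_U|_q\;dm_s(U).$$

Weak convergence is uniform on compact families of continuous functions. So, as $s\to0^+$, the forms $dE(s)$ converge locally uniformly to the form $\Omega$ given by

$$\Omega|_q=-c\int_{\mathrm{Gr}}\Psi_U|_q\;d\nu_q(U).$$

By (2) and the equivariance of $\Psi_U$, the form $\Omega$ is invariant.

### Step 3. Periods over tori

Write $N=N_p$ and $T_t=N(\mathbb Z)\backslash N\cdot q_t$. We claim that there are numbers $M_j(s)$, independent of $t$, such that

$$\int_{T_t}E(s)=\sum_{j=0}^2M_j(s)\,t^{\,e_j+(jn-2p)s},\tag{3}$$

where

$$e_0=4-2n,\qquad e_1=3-n-p,\qquad e_2=4-2p.$$

Fix a rational plane $U$, and let $j=\dim(U\cap W)$. Its stabilizer $N^U$ in $N$ consists of the $1+\phi$ with $\phi(U)\subset U\cap W$. This is a rational subspace of $N$ of dimension

$$\ell_j=D-(2-j)(p-j).$$

By (1), the form $\eta=h_U^{-s}\omega_U$ is $N^U$-invariant. Absolute convergence allows unfolding, so the $N(\mathbb Z)$-orbit of $U$ contributes

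$$I(t)=\int_{N^U(\mathbb Z)\backslash N\cdot q_t}\eta$$

to the left side of (3).

A complement of $U\cap W$ in $U$ is a graph over a subspace of $0\times\mathbb R^{n-p}$. Hence there is $u\in N$ such that $u^{-1}U$ is invariant under every $d_t$. Put $g_t=ud_tu^{-1}$. It preserves $U$, with determinant $t^j$ on $U$ and $t^{p-j}$ on $V/U$. By (1),

$$g_t^*\eta=t^{(jn-2p)(1+s)}\eta.$$

Moreover, $g_t$ maps $N\cdot q_1$ onto $N\cdot q_t$ preserving orientation, and it conjugates the lattice $t^{-1}N^U(\mathbb Z)$ to $N^U(\mathbb Z)$. Since $\eta$ is $N^U$-invariant, rescaling the lattice by $t^{-1}$ multiplies the integral by $t^{-\ell_j}$. Thus

$$I(t)=t^{(jn-2p)(1+s)-\ell_j}\,I(1).$$

Since $jn-2p-\ell_j=e_j$, summing over orbits proves (3).

Suppose $p=2$. Then $U=W$ is the only plane with $j=2$. If $\pi$ is the standard projection onto $W$, the orthogonal projection for $(1+\phi)\cdot q_1$ is $\pi-\phi$. Also $h_W(q_1)=1$. Hence $M_2(s)=\pm1$, with a sign depending only on the orientation of $N$.

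### Step 4. Stokes' theorem

The group $N$ is an affine space of matrices. Send $(u_0,\dots,u_i)$ to the simplex $(t_j)\mapsto(\sum t_ju_j)\cdot q_t$. This defines a chain map $\tau_t$ on $C_*(N(\mathbb Z))$, and $\tau_t(z)$ is a fundamental cycle of $T_t$.

The geodesic homotopy from $\sigma_{q_t}$ to $\tau_t$ gives a chain $K_t$ with $\partial K_t=\tau_t(z)-\sigma_{q_t}(z)$. After translation by $d_t^{-1}$, its simplices converge in $C^1$ to constants, as in Lemma 1. So $\int_{K_t}\Omega\to0$.

Put $B_t=\sigma_{q_t}(C)+K_t$. Then $\partial B_t=\tau_t(z)$, so (3) gives

$$\int_{B_t}dE(s)=\sum_{j=0}^2M_j(s)\,t^{\,e_j+(jn-2p)s}.$$

For fixed $t$, the left side tends to $\int_{B_t}\Omega$ as $s\to0^+$. The exponents $(e_0,e_1,e_2)$ are

$$(4-2n,\;1-n,\;0)\quad\text{if }p=2,\qquad (4-2n,\;5-2n,\;8-2n)\quad\text{if }p=n-2.$$

In both cases they are distinct. Taking $t=1,2,4$ therefore gives a Vandermonde system for the $M_j(s)$ that remains invertible at $s=0$. So each $M_j(s)$ has a finite limit $M_j$, and

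$$\int_{B_t}\Omega=M_0t^{e_0}+M_1t^{e_1}+M_2t^{e_2}\qquad\text{for all }t>0.$$

Let $t\to\infty$. If $p=2$, the limit is $M_2=\pm1$. If $p=n-2>2$, all three exponents are negative and the limit is $0$. This proves Proposition 2. ∎

## 4. Proof of Theorem A(1)

Let $n=2k+2$, so that $D=4k$.

### Stable forms vanish on $\mathrm{Aut}\,F_m$

By the first fundamental theorem of invariant theory for $O(n)$, every invariant form on $X_n$ is a polynomial in the forms $\mathrm{tr}((q^{-1}dq)^i)$. The same polynomial extends $\Omega$ to an invariant form on each $X_m$ with $m\ge n$. These extensions are compatible with the totally geodesic embeddings $q\mapsto q\oplus q'$, where $q'$ is constant.

Galatius [Ga] proved that $B\mathrm{Aut}\,F_\infty$ has the homology of a component of $QS^0$. In particular,

$$\varinjlim_m H_i(\mathrm{Aut}\,F_m;\mathbb R)=0\qquad(i>0).$$

Every $(D+1)$-cycle $Z$ of $\mathrm{Aut}\,F_{n+1}$ thus bounds in some $\mathrm{Aut}\,F_m$. By Stokes' theorem,

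$$\langle\Omega,Z\rangle_q=0\qquad\text{for all }q\in X_{n+1}.\tag{4}$$

### The torus does not bound in $\mathrm{Aut}\,F_n$

Let $z\in C_D(A)$ be a fundamental cycle. We first fill it after one stabilization, as in [CV2, CHKV], keeping track of where the filling lies.

Add a generator $y$, and define $\alpha:x_1\mapsto x_1y$ and $\beta:y\mapsto ya$. Then

$$\rho_1=\alpha^{-1}\beta\alpha\beta^{-1},$$

and $\alpha,\beta$ commute with the other $4k-1$ generators of $A$. Let $\Lambda=\langle A,\alpha,\beta\rangle$. The inclusion $A\to\Lambda$ factors through $F(\alpha,\beta)\times\mathbb Z^{4k-1}$, where $[\rho_1]\times[\mathbb Z^{4k-1}]=0$. Hence $z=\partial C'$ for a chain $C'$ of $\Lambda$.

Let $d_t'$ scale $a,b$ by $t$, scale $y$ by $t^{1/2}$, and fix the $x_i$. The image of $\Lambda$ in $GL_{n+1}(\mathbb Z)$ satisfies the hypothesis of Lemma 1 for $d'_t$. With $q_t'=d'_t\cdot q_1=q_t\oplus(t^{-1})$, we obtain $\langle\Omega,C'\rangle_{q'_t}\to0$.

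Suppose that also $z=\partial C$ for a chain $C$ of $\mathrm{Aut}\,F_n$. Apply (4) to the cycle $C-C'$:

$$\langle\Omega,C\rangle_{q_t}=\langle\Omega,C'\rangle_{q_t'}\longrightarrow0 .$$

Proposition 2 says that this limit is $\pm1$, a contradiction. Hence $[A]\ne0$ in $H_D(\mathrm{Aut}\,F_n)$.

### Passage to $\mathrm{Out}\,F_n$

Let $H=H_1(F_n)$, and let $\pi:\mathrm{Aut}\,F_n\to\mathrm{Out}\,F_n$ be the projection. We use a standard crossed homomorphism; compare [Ka].

The abelianized Fox Jacobian of an automorphism $\phi$ has determinant a unit of $\mathbb Z[\mathbb Z^n]$, hence a signed monomial. Let $\vartheta(\phi)\in H$ be its exponent. The chain rule shows that $\vartheta$ is a crossed homomorphism. Direct calculation gives

$$\vartheta(\rho_i)=0,\qquad \vartheta(\lambda_i)=b,\qquad \vartheta(\text{conjugation by }g)=(n-1)[g].$$

The Hochschild–Serre spectral sequence gives an exact sequence

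$$H_{D-1}(\mathrm{Out}\,F_n;H)\longrightarrow H_D(\mathrm{Aut}\,F_n)\xrightarrow{\ \pi_*\ }H_D(\mathrm{Out}\,F_n).$$

By compatibility with cap products, the first map followed by $\pi_*(-\cap\vartheta)$ is multiplication by $\pm(n-1)$. So $\pi_*(-\cap\vartheta)$ is injective on $\ker\pi_*$. It therefore suffices to show that $\pi_*([A]\cap\vartheta)=0$.

On $A$ we have $\vartheta=\xi_0\otimes b$ for some $\xi_0\in H^1(A)$. Consider the linear map

$$f:H^1(A)\to H_{D-1}(\mathrm{Out}\,F_n;H),\qquad \xi\mapsto([A]\cap\xi)\otimes b.$$

Permuting the edges of $\Theta_k$ gives a subgroup $S_{2k+1}\subset\mathrm{Out}\,F_n$. It normalizes $A$ and fixes $b\in H$. It acts on $H^1(A)$ as two copies of the standard $2k$-dimensional representation, so it fixes $[A]$.

Conjugation acts trivially on group homology, so $f$ is $S_{2k+1}$-invariant. The standard representation has no coinvariants, so $f=0$. Thus $\pi_*([A]\cap\vartheta)=f(\xi_0)=0$, and $\mu_k\neq0$. ∎

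## 5. Proofs of Theorems A(2) and C

**Proposition 3.** For even $n\ge6$, the fundamental classes of $N_2(\mathbb Z)$ and $N_{n-2}(\mathbb Z)$ are nonzero in $H_{2n-4}(GL_n(\mathbb Z))$.

*Proof.* Let $w$ be the order-reversing permutation matrix. Put

$$\theta(g)=wg^{-T}w^{-1},\qquad \iota(q)=wq^{-1}w^{-1}.$$

The automorphism $\theta$ exchanges $N_2(\mathbb Z)$ and $N_{n-2}(\mathbb Z)$, so it suffices to treat $N_2(\mathbb Z)$.

The isometry $\iota$ is $\theta$-equivariant. It sends the point $q_t$ for $p=2$ to a scalar multiple of the point $q_t$ for $p=n-2$. Scaling the base point does not change $\langle\Omega,-\rangle$, because scalars commute with $GL_n(\mathbb Z)$ and preserve $\Omega$.

Inversion has derivative $-1$ at $q_1$, and $\Omega$ is invariant of odd degree. Hence $\iota^*\Omega=-\Omega$.

Suppose a fundamental cycle of $N_2(\mathbb Z)$ bounds a chain $C$. Then

$$\langle\Omega,\theta C\rangle_{\iota(q_t)}=-\langle\Omega,C\rangle_{q_t}.$$

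By Proposition 2, the left side tends to $0$ and the right side to $\mp1$. This is a contradiction. ∎

Since $A\cong N_2(\mathbb Z)$, this proves Theorem A(2). It also gives a second proof of Theorem A(1) for $k\ge2$. The case $n=6$ is consistent with the computation $H^8(SL_6(\mathbb Z))\cong\mathbb Q$ in [EGS].

*Proof of Theorem C.* Let $Y=Y_{K_4}$, a graph of rank $7$, and let $B=A_{K_4}\cong\mathbb Z^8$.

For a nontrivial character $\chi:\pi_1Y\to\{\pm1\}$, the twisted homology $H_1(Y;\mathbb Z_\chi)$ is free of rank $6$. The stabilizer $\Gamma_\chi\subset\mathrm{Out}\,F_7$ acts on it up to sign, giving a homomorphism

$$P_\chi:\Gamma_\chi\to GL_6(\mathbb Z)/\{\pm1\};$$

compare [GL]. The target has the same rational homology as $GL_6(\mathbb Z)$.

The group $\mathrm{Out}\,F_7$ permutes the nontrivial characters transitively. Transfer $\mu(K_4)$ to one stabilizer and apply its representation. By the double coset formula, the result is

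$$\sum_\chi (P_\chi)_*[B_\chi]\in H_8(GL_6(\mathbb Z)).\tag{5}$$

Here $\chi$ runs over representatives of the $B$-orbits, and $B_\chi$ is the stabilizer of $\chi$ in $B$. A term vanishes if $P_\chi$ has nontrivial kernel on $B_\chi$, since the image is then abelian of rank less than $8$. We show that exactly one term is nonzero.

*Suppose $\chi(a_v)=-1$ for some $v$.* For a half-edge $h$ at $v$, the nontrivial element $\delta_h^2$ lies in $B_\chi$. It changes twisted chains by multiples of $(1+\chi(a_v))a_v=0$. So this term vanishes.

*Suppose $\chi(a_v)=1$ for all $v$.* Then $B_\chi=B$, and

$$H_1(Y;\mathbb Z_\chi)=\bigoplus_v\mathbb Za_v\oplus Q,\qquad Q=H_1(K_4;\mathbb Z_\chi)\cong\mathbb Z^2 .$$

Trivialize the local system at each vertex. For $h$ at $v$, the map $\delta_h$ acts by $z\mapsto z+f_h(z)a_v$, where $f_h\in Q^*$ is the flow into $v$ along $h$. Thus $B$ maps to $N_4(\mathbb Z)=\bigoplus_vQ^*$ by the direct sum of four maps $\mathbb Z^3/\mathbb Z\to Q^*$.

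The map at $v$ is injective exactly when the three $f_h$ at $v$ have no common nonzero kernel. This means that the triangle opposite $v$ supports no nonzero twisted cycle, or equivalently that $\chi=-1$ on that triangle.

The four triangles generate $H_1(K_4;\mathbb Z/2)$, with the single relation that their sum is zero. So exactly one character equals $-1$ on all four. For that character, $B$ maps isomorphically onto a finite-index subgroup of $N_4(\mathbb Z)$, and the term is nonzero by Proposition 3.

Hence (5) is nonzero, and so is $\mu(K_4)$. ∎

## 6. Proof of Theorem B

### The Eisenstein classes

We recall the construction in [CHKV]. Let $\Gamma_{n,r}$ be the group of homotopy classes of self-equivalences of a rank $n$ graph fixing $r$ leaves. There is a natural surjection $F_n^r\rtimes\mathrm{Aut}\,F_n\to\Gamma_{n,r}$, in which the $i$th copy of $F_n$ drags the $i$th leaf. Using one leaf as base point gives

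$$\Gamma_{n,r}\cong F_n^{r-1}\rtimes\mathrm{Aut}\,F_n .$$

Let $m=2k+2$, let $F_2=F(a,b)$, and let $L=H_1(F_2)$. The extension $F_2^m\to\Gamma_{2,m}\to GL_2(\mathbb Z)$ gives

$$H_{m+1}(\Gamma_{2,m})=H_1(GL_2(\mathbb Z);L^{\otimes m}).$$

Glue $2k+1$ of the leaves to those of a rank one graph with loop $c$. Taking the product with the fundamental class of $\langle c\rangle^{2k}\subset\Gamma_{1,2k+1}$ defines the assembly map

$$H_{m+1}(\Gamma_{2,m})\longrightarrow H_{4k+3}(\mathrm{Aut}\,F_{2k+3}).\tag{6}$$

By the Eichler–Shimura isomorphism, each summand $\mathrm{Sym}^{2k}L\otimes\det$ of $L^{\otimes m}$ contributes the dual of the space of modular forms of weight $2k+2$. The Eisenstein line is the annihilator of the cusp forms. Equivalently, it is the image of the first homology of the cusp subgroup $\langle u\rangle$, where $u:b\mapsto ba$.

Thus $\mathcal E_k$ is the image under (6) of a class $[u]\otimes v$, where $v\in L^{\otimes m}$ is $u$-invariant, of degree $m-1$ in $a$ and degree $1$ in $b$. We show that (6) kills every such class.

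### Reduction to rank three

Let $b_{(i)}$ be the tensor with $b$ in position $i$ and $a$ elsewhere. The possible $v$ are spanned by the differences $b_{(i)}-b_{(j)}$, so assume $v$ is such a difference.

Since $2k+1\ge3$, there is a glued leaf $e\notin\{i,j\}$. Writing position $e$ first, we have $v=a\otimes v'$. The tensor $v'$ is $u$-invariant, of degree $2k$ in $a$ and degree $1$ in $b$.

The class $[u]\otimes v$ therefore comes from the subgroup $(\langle a\rangle\times F_2^{m-1})\rtimes\langle u\rangle$ of $\Gamma_{2,m}$. Take $e$ as base point. Modulo $F_2^{m-1}$, dragging $e$ around $a$ becomes conjugation by $a^{\pm1}$. So this subgroup is $F_2^{m-1}\rtimes\mathbb Z^2$, where $\mathbb Z^2$ consists of the automorphisms $b\mapsto a^{l}ba^{l'}$. In its top homology, our class is $\pm[\mathbb Z^2]\otimes v'$.

First glue only the leaf $e$, and collapse the resulting edge. This gives a graph with fundamental group $F_3=F(a,b,c)$ and $r=4k+1$ leaves. The remaining gluings give a homomorphism

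$$F_3^r\rtimes\mathrm{Aut}\,F_3\longrightarrow\Gamma_{3,r}\longrightarrow\mathrm{Aut}\,F_{2k+3}.$$

It thus suffices to show that the class

$$\zeta=[\mathbb Z^2]\otimes v'\otimes c^{\otimes2k}\in H_{r+2}\big((F_2^{m-1}\times\langle c\rangle^{2k})\rtimes\mathbb Z^2\big)$$

vanishes in $H_{r+2}(F_3^r\rtimes\mathrm{Aut}\,F_3)$.

### The symmetry between $a$ and $c$

Let $F=F(a,c)$. Embed $F\times F$ in $\mathrm{Aut}\,F_3$ by letting $(g,g')$ send $b$ to $g^{-1}bg'$. Put

$$K=F_3^r\rtimes(F\times F).$$

The group supporting $\zeta$ lies in $K$. The subgroup $\mathrm{Aut}\,F\subset\mathrm{Aut}\,F_3$, fixing $b$, normalizes $K$. So it suffices to show that $\zeta$ vanishes in the $\mathrm{Aut}\,F$-coinvariants of

$$H_{r+2}(K)=H_2\big(F\times F;\,H_1(F_3)^{\otimes r}\big).$$

This equality holds because $F_3^r$ and $F\times F$ have homological dimensions $r$ and $2$.

Let $R=H_1(F)$, with basis $a,c$. Let $M_i\subset H_1(F_3)^{\otimes r}$ be the span of the monomials containing at most $i$ copies of $b$. Each $M_i$ is a submodule for $(F\times F)\rtimes\mathrm{Aut}\,F$. The class $\zeta$ comes from $H_2(F\times F;M_1)$.

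The group $F\times F$ acts trivially on $M_0=R^{\otimes r}$ and on $M_1/M_0=(R^{\otimes(r-1)})^{\oplus r}$. Also $H_2(F\times F)=R^{\otimes2}$. We obtain an exact sequence of $\mathrm{Aut}\,F$-modules

$$0\to R^{\otimes(r+2)}\to H_2(F\times F;M_1)\to I\to0,\qquad I\subset\big(R^{\otimes(r+1)}\big)^{\oplus r}.$$

On the two outer terms, $\mathrm{Aut}\,F$ acts through the natural action of $GL_2(\mathbb Z)$.

Since $r+2$ is odd, the matrix $-1$ acts by $-1$ on the first term, which therefore has no coinvariants. By right exactness of coinvariants, it remains to show that the image $\bar\zeta\in I$ vanishes in the coinvariants of $I$.

The class $[\mathbb Z^2]$ maps to $\pm a\otimes a\in R^{\otimes2}$. Hence $\bar\zeta$ has degree $2k+2$ in $a$ and degree $2k$ in $c$. It therefore has weight $2$ for the diagonal torus of $SL_2$.

Because $SL_2(\mathbb Z)$ is Zariski dense in $SL_2$, the subspace $I$ is an algebraic representation of $SL_2$. Every $SL_2(\mathbb Z)$-invariant functional on $I$ is $SL_2$-invariant, and so vanishes on vectors of nonzero weight. Thus $\bar\zeta$ is zero in the coinvariants, and $\mathcal E_k=0$. ∎
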